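\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{A Differentiable Radius Sphere Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We prove that a complete Riemannian manifold with sectional curvature at least $1$ and radius greater than $\pi/2$ bounds a parallelizable manifold. In every even dimension it is therefore diffeomorphic to the standard sphere, and the constant $\pi/2$ is sharp. The proof applies triangle comparison at all base points simultaneously and recovers the smooth invariant from a count of periodic orbits. In even dimensions we also obtain a differentiable sphere theorem for volume greater than half that of the unit sphere, and a proof of the differentiable quarter--pinched sphere theorem without Ricci flow.
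\end{abstract}

\section{Introduction}

Let $M$ be a complete, connected Riemannian manifold of dimension $n\geq 2$, and for $o\in M$ let $L_o$ be the distance function from $o$. The sphere theorems that rest on Toponogov's comparison theorem have a common last step: a distance function is shown to have only two critical points. Grove and Shiohama \cite{GS} proved in this way that $M$ is homeomorphic to a sphere when $\sec\geq1$ and the diameter exceeds $\pi/2$. Versions with a surface of revolution as the model were given by Kondo and Ohta \cite{KO} and by Hebda and Ikeda \cite{HI}. One such function cannot determine the smooth structure, because every homotopy sphere of dimension at least five carries a function with two critical points. Nor can positive curvature, which has recently been found on exotic spheres in dimension $7$ \cite{Ou,HLY} and in dimensions $8$ and $10$ \cite{GG}. Differentiable conclusions have required strong assumptions, such as almost maximal volume \cite{OSY}, the existence of $n-2$ points at mutual distances greater than $\pi/2$ \cite{GW}, or quarter--pinching, for which Brendle and Schoen \cite{BS} used the Ricci flow.

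In this paper the hypothesis is placed on the \emph{radius}
$$\rad M=\min_{o\in M}\max_{q\in M}L_o(q).$$
The condition $\rad M>\pi/2$ was studied by Grove and Petersen \cite{GP}, who showed that it gives a topological sphere theorem even for Alexandrov spaces of curvature at least $1$. On the differentiable side, Weiss \cite{W} used families of Morse functions to exclude quarter--pinching on certain exotic spheres of dimension $4k-1$, and Grove and Wilhelm \cite{GW} carried this approach over to lower curvature bounds. The spheres treated in this way bound parallelizable manifolds. We exclude all those which do not.

\begin{theorem}[Radius Sphere Theorem]\label{t:main}
Let $M$ be a complete Riemannian $n$--manifold with $\sec\geq1$ and $\rad M>\pi/2$. Then $M$ is a homotopy sphere which bounds a parallelizable manifold. If $n$ is even, then $M$ is diffeomorphic to the standard sphere $S^n$.
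\end{theorem}

\begin{remark}
(i) Real projective space with $\sec=1$ and complex projective space with $1\leq\sec\leq4$ have radius $\pi/2$. (ii) In odd dimensions the theorem confines $M$ to the finite cyclic group $bP_{n+1}$ of \cite{KM}. For $n\equiv1\pmod 4$ this leaves only $S^n$ and the Kervaire sphere. Our method does not distinguish the elements of $bP_{n+1}$, so the differentiable problem in odd dimensions is not completely settled here.
\end{remark}

The theorem follows from a result in which curvature does not appear. By the \emph{Euler field} of a point we mean the vector field $r\,\partial/\partial r$ in normal coordinates about it.

\begin{definition}\label{d:ns}
A \emph{north--south family} on a compact Riemannian manifold $M$ consists of a continuous map $A:M\to M$ without fixed points and of smooth vector fields $X_o$, $o\in M$, continuous in $o$ for the $C^\infty$ topology, with the following properties.
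\begin{enumerate}
\item On balls of a fixed radius about $o$ and $A(o)$, $X_o$ equals the Euler field of $o$ and the negative of the Euler field of $A(o)$, respectively.
\item Apart from these two zeros, every trajectory of $X_o$ runs from $o$ to $A(o)$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t:ns}
Suppose that $M$ carries a north--south family. Then $M$ is a homotopy sphere. If its invariant $\alpha(M)\in KO_n$ vanishes, which is automatic unless $n\equiv1,2\pmod 8$, then $M$ bounds a parallelizable manifold, and for even $n$ it is diffeomorphic to $S^n$.
\end{theorem}

\begin{remark}
The use of families in sphere theorems goes back to Gromoll \cite{Gr} and Weiss \cite{W}. The bundle in Section 3 is a variant of the construction behind the Hatcher--Waldhausen map \cite{Wa}, which Rognes \cite{Ro} showed to be $2$--locally injective on homotopy groups in low degrees. Our invariant is modeled on the cyclotomic trace \cite{BHM} and on Fuller's treatment of periodic points \cite{F,MP}, and the operation in Section 4 resembles the logarithm of Rezk \cite{Re}. We use no algebraic $K$--theory. The main new ingredient is Theorem \ref{t:detect}, which holds in all degrees and at all primes.
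\end{remark}

The sections are arranged as follows. In Section 2 we obtain a north--south family from triangle comparison. In Section 3 we associate to such a family a sphere bundle over $S^{n+1}$ whose clutching class is the framed bordism class of $M$. In Section 4 we introduce a necklace operation in stable cohomotopy and show that it detects the cokernel of $J$. In Section 5 we prove that the operation vanishes on the clutching class. Section 6 completes the proofs of Theorems \ref{t:ns} and \ref{t:main}. Section 7 contains applications, including a differentiable form of the sphere theorem in \cite{HI}.

\section{The Antipodal Map}

For $q\neq o$, call a vector in $T_qM$ \emph{ascending for $o$} if it makes an obtuse angle with every minimizing geodesic from $q$ to $o$. The point $q$ is \emph{critical} for $L_o$ if there is no such vector.

\begin{proposition}\label{p:crit}
A compact Riemannian manifold carries a north--south family if it satisfies the following two conditions.
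\begin{enumerate}
\item For every $o$, the function $L_o$ has exactly one critical point $A(o)\neq o$.
\item There is a $\delta>0$ such that, whenever $0<d(q,A(o))\leq\delta$, the initial vector of every minimizing geodesic from $q$ to $A(o)$ is ascending for $o$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $A(o)$ is the only maximum point of $L_o$, the map $A$ is continuous. Decrease $\delta$ so that it is less than the injectivity radius and the $\delta$--balls about $o$ and $A(o)$ are always disjoint.

The ascending vectors at $q$ form a convex cone. The condition of being ascending is open in $o$ and in the vector, because limits of minimizing geodesics are minimizing. A partition of unity on $\{(o,q):q\neq o,A(o)\}$ therefore gives a smooth field of ascending vectors. The Euler field of $o$ is ascending on the punctured $\delta$--ball about $o$. By (2), the negative of the Euler field of $A(o)$ is ascending on the punctured $\delta$--ball about $A(o)$. Patch the three fields with cutoff functions of $d(o,q)$ and $d(A(o),q)$.

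The resulting field $X_o$ satisfies Definition \ref{d:ns}(1) and is ascending except at $o$ and $A(o)$. By the first variation formula, $L_o$ increases along its trajectories at a rate bounded from below on compact subsets of $M\setminus\{o,A(o)\}$. This gives Definition \ref{d:ns}(2).
\end{proof}

The antipodal map in the next proof is that of \cite{GP}.

\begin{proposition}\label{p:radius}
If $\sec\geq1$ and $\rad M>\pi/2$, then $M$ carries a north--south family.
\end{proposition}

\begin{proof}
If minimizing geodesics from $q$ to $o$ and from $q$ to $q'$ meet at an angle at most $\pi/2$, then Toponogov's theorem gives
\begin{equation}\label{e:hinge}
\cos d(o,q')\geq\cos d(o,q)\,\cos d(q,q').
\end{equation}

First let $q'$ be a point farthest from $o$, and let $q\neq q'$ satisfy $d(o,q)>\pi/2$. The right side of (\ref{e:hinge}) exceeds $\cos d(o,q)$, so (\ref{e:hinge}) would give $d(o,q')<d(o,q)$. Hence every minimizing geodesic from $q$ to $q'$ starts in an ascending direction. In particular the farthest point $q'=A(o)$ is unique, it is the only critical point at distance greater than $\pi/2$, and condition (2) of Proposition \ref{p:crit} holds for any $\delta<\rad M-\pi/2$.

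The map $A$ is continuous and has no fixed point, and $M$ is homeomorphic to a sphere by \cite{GS}. Thus $A$ has degree $\pm1$ and is onto. Now let $0<d(o,q)\leq\pi/2$, and choose $q'$ with $A(q')=o$. Then $\cos d(o,q')<0$. If (\ref{e:hinge}) held, then $\cos d(q,q')$ would be negative and smaller than the right side of (\ref{e:hinge}). This would give $d(o,q')<d(q,q')$, although $o$ is farthest from $q'$. Hence the direction from $q$ to $q'$ is ascending for $o$. This proves condition (1).
\end{proof}

\section{The Sphere Bundle}

In this section $M$ carries a north--south family. Let $\Phi^t$ be the flow of $X_o$. For $v\in T_oM$ the point $\Phi^t(\exp_o(e^{-t}v))$ is independent of $t$ when $t$ is large. This defines a diffeomorphism of $T_oM$ onto $M\setminus\{A(o)\}$, which extends to a homeomorphism
$$g_o:T_oM\cup\{\infty\}\to M$$
depending continuously on $o$. Use $y=v/|v|^2$ as a coordinate at $\infty$, and write $k_o(y)$ for the expression of $\exp_{A(o)}^{-1}\circ g_o$ in this coordinate. By Definition \ref{d:ns}(1) there is an $r_0>0$, independent of $o$, such that
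\begin{equation}\label{e:cone}
k_o(\lambda y)=\lambda k_o(y)\qquad\text{for } |y|\leq r_0,\ 0\leq\lambda\leq1.
\end{equation}
In particular $M$ is the union of two smooth discs glued along their boundaries.

Assume from now on that $n\geq8$. By a \emph{framing} we mean a trivialization of $TM\oplus\R$. Framings exist by \cite{KM}, and each determines a framed bordism class $x_M$ in the stable stem $\pi_n^s$. A framing also identifies $T_oM\cup\{\infty\}$, which is the unit sphere of $T_oM\oplus\R$, with $S^n$. Thus we have homeomorphisms $g_o:S^n\to M$.

Let $\Sigma M\cong S^{n+1}$ be the suspension of $M$, with coordinates $(o,t)\in M\times[-2,2]$. Let $E\to\Sigma M$ be the bundle which is a product with fiber $S^n$ over $t\leq0$ and a product with fiber $M$ over $t\geq0$, the two parts being glued by the maps $g_o$.

\subsection{The clutching class}

Write $\Sp$ for the sphere spectrum and $\pi^0$ for unreduced stable cohomotopy. The homotopy fibers of $\Sigma^\infty S^n_+\to\Sp$ and $\Sigma^\infty M_+\to\Sp$ are both $n$--spheres. Identify them so that $g_o$ has degree one. The maps $g_o$ then define an element of $\pi^0(M)=\Z\oplus\pi_n^s$ of the form $1+x$. We call $x$ the \emph{clutching class}.

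\begin{lemma}\label{l:clutch}
$x=\pm x_M$.
\end{lemma}

\begin{proof}
The family $g_o^{-1}$ is homotopic to the family of collapse maps $M\to T_oM\cup\{\infty\}$ of small balls about $o$. By means of the framing, these collapse maps form a stable map $M_+\wedge M_+\to S^n$. This is the pairing of Atiyah duality. It induces an isomorphism $D$ of $\pi_*^s$--modules from the stable homotopy to the stable cohomotopy of $M_+$. Up to signs, $D$ takes the fundamental class $[M]\in\pi_n^s(M_+)$ to $1$, and the class $[pt]$ of a point to the map $M\to S^n$ of degree one.

The augmentation $M_+\to S^0$ takes $[M]$ to $x_M$. Hence $[M]-x_M[pt]$ generates $\pi_n$ of the homotopy fiber of $\Sigma^\infty M_+\to\Sp$. By the definition of $x$, its image under $D$ is $\pm(1+x)^{-1}=\pm(1-x)$. On the other hand, this image is $\pm(1\pm x_M)$.
\end{proof}

\begin{lemma}\label{l:section}
For every element of the coset $x+\im J$ there is a framing for which that element is the clutching class and $E$ has a section.
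\end{lemma}

\begin{proof}
Changing the framing by $\gamma\in\pi_nSO(n+1)$ changes $x$ by $\pm J(\gamma)$, and $\pi_nSO(n+1)\to\pi_nSO$ is onto. So any element of the coset can be reached.

Fix $e\in S^n$. The bundle has a section if the map $o\mapsto g_o(e)$ has degree zero. Up to sign this degree is the Hopf invariant of the Hopf construction on $(o,v)\mapsto g_o(v)$. It is therefore zero for even $n$, and it is even for odd $n>7$ by \cite{Ad}. For odd $n$, take $\gamma$ to be the clutching function of $TS^{n+1}$ or its inverse. This changes the degree by $\pm2$, and it does not change $x$ because $\gamma$ is stably trivial.
\end{proof}

\subsection{A self--map}

For $|t|\leq1$ let $z(o,t)$ be the point $\infty$, or equivalently $A(o)$, in the fiber over $(o,t)$. Put $Z=\{z(o,0):o\in M\}$. The gluing maps are diffeomorphisms away from $Z$, so $E\setminus Z$ has a fiberwise smooth structure. Here and below, fiberwise smooth objects are required to have fiber derivatives that are continuous on the total space.

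\begin{lemma}\label{l:phi}
There is a fiberwise map $\varphi:E\to E$, fiberwise homotopic to the identity, with the following properties.
\begin{enumerate}
\item Every periodic point of $\varphi$ is fixed.
\item Over $|t|<1/2$, $\varphi$ maps a neighborhood of the section $z$ onto $z$.
\item The remaining fixed points form a compact set $K\subset E\setminus Z$. The map $\varphi$ is fiberwise smooth near $K$, and at each point of $K$ its derivative is multiplication by a scalar in $[0,1]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose smooth functions $a$ and $b$ with values in $[0,1]$, such that $a=1$ on $[-\frac12,\frac12]$, $a=0$ outside $(-1,1)$, $b=1$ near $0$, and $b=0$ on $[r_0/2,\infty)$. Use the coordinate $y$ near $z(o,t)$, transported by $g_o$ when $t\geq0$. Set
$$\varphi(y)=\bigl(1-a(t)b(|y|)\bigr)y,$$
and let $\varphi$ be the identity elsewhere. Scaling $a$ to zero gives the homotopy. Property (2) is clear, and (1) holds because $|y|$ strictly decreases at every point that is moved.

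By (\ref{e:cone}), for $t>0$ the map $\varphi$ is also multiplication by $1-ab$ in normal coordinates about $A(o)$. This factor is constant near $A(o)$, so $\varphi$ is smooth on the fiber $M$. It is plainly smooth on the fibers $S^n$. At $z(o,t)$, $t\ne0$, its derivative is $1-a(t)$. At any other fixed point the nonnegative function $ab$ vanishes, hence so does its differential, and the derivative of $\varphi$ is $1$.
\end{proof}

\section{Necklaces}

Fix a prime $p$ and a power $m=p^j$ with $j\geq2$. Let $\Gamma$ be the subgroup of the circle group $\T$ generated by $s=e^{2\pi i/m}$. Our reference for equivariant stable homotopy theory is \cite{LMS}.

\subsection{The operation}

Let $F$ be the colimit of the spaces of based $\Gamma$--maps $S^U\to S^U$, where $U$ runs over the representations of $\T$. For a finite complex $X$ with trivial action, $\pi^0_\Gamma(X)=[X,F]$. Write $Q=\Omega^\infty\Sigma^\infty$. The tom Dieck splitting is an equivalence
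\begin{equation}\label{e:td}
\prod_{H\leq\Gamma}Q\bigl(B(\Gamma/H)_+\bigr)\simeq F.
\end{equation}
The group $\T/\Gamma$ acts on $F$ by conjugation, and on $B(\Gamma/H)=E(\T/H)/(\Gamma/H)$ by translation. The transfer maps which give (\ref{e:td}) respect these actions; see \cite[Chapter V]{LMS} and \cite{BHM}. We call the component with $H=1$ the \emph{free component} and denote it by a superscript $\mathrm{fr}$. The factor with $H=\Gamma$ consists of the \emph{inflated} classes, which come from $\pi^0(X)$. They have zero free component.

Let $N:\pi^0(X)\to\pi^0_\Gamma(X)$ be the norm, which sends a family of maps $u:S^k\to S^k$ to its $m$--fold smash power, with $\Gamma$ permuting the factors. Let $\varepsilon:B\Gamma_+\to S^0$ be the augmentation.

\begin{definition}
The \emph{necklace operation} is $\nu_m(u)=\varepsilon\bigl(N(u)^{\mathrm{fr}}\bigr)\in\pi^0(X)$.
\end{definition}

If $u$ is represented by a finite covering, then $\nu_m(u)$ is represented by the covering whose points are the aperiodic necklaces of length $m$ in the fibers. Let $SG$ be the component of degree one in $QS^0$. Since $\nu_m(1)=0$, the operation is represented by a based map from $SG$ to the component of degree zero. Hence $x\mapsto\nu_m(1+x)$ is an endomorphism of $\pi_n^s$ for $n>0$.

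Let $V$ be an elementary abelian $p$--group, $\B(V)$ its Burnside ring, and $I(V)$ the augmentation ideal. An element $u$ of $\B(V)\otimes\Z_p$ is determined by its \emph{marks} $u(H)\in\Z_p$, $H\leq V$, which for a $V$--set count the points fixed by $H$. By the Segal conjecture for $V$ \cite{AGM},
$$[BV,SG]=1+I(V)\otimes\Z_p.$$
This is an identification of compact spaces, the left side being the inverse limit of the finite sets of homotopy classes on the skeleta of $BV$. All the marks of such a class are congruent to $1$ modulo $p$.

\begin{lemma}\label{l:marks}
Let $u\in[BV,SG]$, and let $H\leq V$ have order $p^r$. Then
\begin{equation}\label{e:marks}
\nu_m(u)(H)=\frac{u(H)^m-1}{m}-p^{r-1}\,\frac{u(H)^{m/p}-1}{m/p}+\frac{p-1}{m}\sum_{H'}\bigl(u(H')^{m/p}-1\bigr),
\end{equation}
where $H'$ runs over the subgroups of index $p$ in $H$.
\end{lemma}

\begin{proof}
By continuity we may assume $u\in\B(V)$. Represent $u$ by a $V$--map of a representation sphere. Its $m$--fold smash power is an element $T\in\B(V\times\Gamma)$ whose image in $\pi^0_\Gamma(BV)$ is $N(u)$. Taking degrees on fixed sets shows that the mark of $T$ at a subgroup $\Lambda$ is $u(\Lambda\cap V)^{l}$, where $l$ is the index of the projection of $\Lambda$ in $\Gamma$.

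For a finite $(V\times\Gamma)$--set $T$, the augmentation of the free component is the $V$--set of free $\Gamma$--orbits in $T$. A point has a free orbit exactly when it is not fixed by the subgroup $\Gamma_1$ of order $p$. Hence the number of free orbits fixed by $H$ is
$$\frac1m\sum_{\psi:H\to\Gamma}\bigl(T(\Lambda_\psi)-T(\Lambda_\psi\Gamma_1)\bigr),$$
where $\Lambda_\psi$ is the graph of the homomorphism $\psi$. This formula is additive, so it holds for virtual sets. In our case $\psi=0$ contributes $u(H)^m-u(H)^{m/p}$ to the sum, and each of the $p^r-1$ other homomorphisms contributes $u(\ker\psi)^{m/p}-u(H)^{m/p}$. Each $H'$ is the kernel of $p-1$ of them. Collecting terms gives (\ref{e:marks}).
\end{proof}

\subsection{Detecting the cokernel of $J$}

Let $\pi:SG\to G/O$ be the natural map, and let $\alpha:\pi_n^s\to KO_n$ be the unit homomorphism. We use the following consequences of Sullivan's splittings of $SG$ and $G/O$; see \cite[Chapter V]{May} and \cite[Chapter 5]{MM}. There are a simply connected space $C=\operatorname{Cok}J_p$, whose homotopy groups are finite $p$--groups, and a map $\iota:C\to SG$ such that:
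\begin{enumerate}
\item[(C1)] $\pi\iota$ has a left homotopy inverse $\rho:G/O\to C$.
\item[(C2)] The composite of $\iota$ with the unit map $SG\to BO$ is null--homotopic.
\item[(C3)] For $n\geq3$, the $p$--primary part of $\ker\alpha$ is contained in $\im J+\iota_*\pi_nC$.
\end{enumerate}

\begin{theorem}\label{t:detect}
If $c\in\pi_nC$ and $\nu_m(1+\iota_*c)=0$, then $c=0$.
\end{theorem}

The proof studies the iterates of the map $\Theta:SG\to SG$ which represents the operation $u\mapsto u-\nu_m(u)$.

\begin{lemma}\label{l:iterate}
Let $\beta:BV\to C$ be any map. On any given finite skeleton of $BV$, the map $\pi\Theta^l\iota\beta$ is null--homotopic for all sufficiently large $l$.
\end{lemma}

\begin{proof}
Put $u_l=\Theta^l\iota\beta$. By (C2), $u_0$ has image $1$ in $K^0(BV)$, which is the completed representation ring of $V$ \cite{At}. The character of this image at $v\in V$ is the mark $u_0(\langle v\rangle)$. Thus $u_0(H)=1$ for all cyclic $H$. By (\ref{e:marks}), the same is true of every $u_l$.

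Let $\mu=\{1\}$ if $p$ is odd and $\mu=\{\pm1\}$ if $p=2$. We claim that the $p$--adic distance from $u_l(H)$ to $\mu$ tends to zero for every $H$. Use induction on the rank $r$ of $H$, and suppose $r\geq2$. Write $u_l(H)=\omega(1+y)$, where $\omega\in\mu$, and where $y\in p\Z_p$ if $p$ is odd and $y\in4\Z_2$ if $p=2$. Then $y^{i-1}/i\in p\Z_p$ for all $i\geq2$. Hence, for every power $a$ of $p$,
$$\frac{(1+y)^a-1}{a}=y+\sum_{i\geq2}\binom{a-1}{i-1}\frac{y^i}{i}\ \in\ y+py\Z_p.$$
Since $j\geq2$, we have $\omega^{m/p}=1$. So the first term of (\ref{e:marks}) lies in $y+py\Z_p$, and the second lies in $py\Z_p$ because $r\geq2$. The third term $\delta_l$ tends to zero by induction. As $\omega\equiv1\pmod p$, we obtain
$$u_{l+1}(H)\in\omega+py\Z_p-\delta_l.$$
Thus the distance to $\mu$ at step $l+1$ is at most the larger of $|\delta_l|$ and $1/p$ times the distance at step $l$. The claim follows.

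Consequently every limit point $u$ of the sequence $u_l$ has all its marks in $\mu$. On a given finite skeleton, each $u_l$ with $l$ large agrees with some limit point. It remains to show that $\pi u$ is null--homotopic on finite skeleta. If $p$ is odd, then $u=1$.

Let $p=2$. If $H$ has index at least $4$, choose $H''\supset H$ with $H''/H\cong(\Z/2)^2$, and let $H_1,H_2,H_3$ be the intermediate subgroups. Burnside's lemma for $H''/H$ gives
$$u(H)+u(H_1)+u(H_2)+u(H_3)\equiv0\pmod4,$$
so $u(H)=u(H_1)u(H_2)u(H_3)$. Hence $u$ is determined by its marks at the subgroups of index at most $2$. For a real representation $U$, the class of $-1:S^U\to S^U$ has marks $(-1)^{\dim U^H}$. Taking $U$ to be a sum of characters, we can realize any prescribed signs on the subgroups of index at most $2$. Therefore $u$ is such a class. On a finite skeleton it is represented by an orthogonal automorphism of a vector bundle. It lifts to $O$, and so it vanishes in $G/O$.
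\end{proof}

\begin{proof}[Proof of Theorem \ref{t:detect}]
The space $SG$ has the homology of the infinite symmetric group \cite{BP}, and the mod $p$ cohomology of a symmetric group is detected on its elementary abelian $p$--subgroups \cite{Q}. By (C1), $C$ is a retract of $SG$. Hence finitely many maps $\beta:BV\to C$ jointly detect $H^k(C;\Z/p)$ for $k\leq n+1$. By Lemma \ref{l:iterate}, when $l$ is large the map
$$f=\rho\pi\Theta^l\iota:C\to C$$
induces zero on reduced mod $p$ cohomology, and so on reduced mod $p$ homology, in degrees at most $n+1$.

The mapping telescope of $f$ is simply connected, its homotopy groups are finite $p$--groups, and its reduced mod $p$ homology vanishes in these degrees. By the Hurewicz theorem it is $n$--connected. Thus $f_*$ is nilpotent on $\pi_nC$. The hypothesis says that $\Theta_*$ fixes $\iota_*c$, so $f_*c=c$ by (C1). Therefore $c=0$.
\end{proof}

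\section{Periodic Points}

Let $E$, $x$ and $\varphi$ be as in Section 3, with a framing for which $E$ has a section. Let $E^m\to\Sigma M$ be the $m$--fold fiber product. The group $\Gamma$ permutes its factors, and the generator $s$ is a fiberwise $\Gamma$--map. We compute the trace of $s$ in $\pi^0_\Gamma(\Sigma M)$ in two ways.

\subsection{The fixed point index}

We use the equivariant fiberwise fixed point index \cite{D,DP,U}. Let $P$ be a bundle of compact $\Gamma$--manifolds over a finite complex $X$, and let $O\subset P$ be open and invariant. A fiberwise $\Gamma$--map $h:O\to P$ with compact fixed set has an index in $\pi^0_\Gamma(X)$. The index depends only on $h$ near the fixed set, and it is invariant under homotopies with compact fixed set. It is unchanged by restriction to a subbundle which contains the image of $h$. When $O=P$, it is the trace of $h$ on the fiberwise suspension spectrum $\Sigma^\infty P_+$.

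\begin{proposition}\label{p:inflated}
The trace of $s$ on $\Sigma^\infty E^m_+$ is inflated.
\end{proposition}

\begin{proof}
The map $s$ is equivariantly homotopic to
$$\Psi(q_1,\dots,q_m)=(\varphi(q_2),\dots,\varphi(q_m),\varphi(q_1)).$$
A fixed point of $\Psi$ is a periodic orbit of $\varphi$. By Lemma \ref{l:phi}(1), the fixed set of $\Psi$ is the fixed set of $\varphi$, placed on the diagonal $E\subset E^m$.

Choose a fiberwise Riemannian metric on $E\setminus Z$. An $m$--tuple near the diagonal copy of $K$ has a center of mass $c$, so that $q_i=\exp_cv_i$ with $\sum v_i=0$. Let $R_\lambda$ replace each $v_i$ by $\lambda v_i$, and put $\Psi_\lambda=R_\lambda\Psi$ near $K$, for $0\leq\lambda\leq1$. Near the section $z$ over $|t|<1/2$, the map $\Psi$ already takes values in the diagonal by Lemma \ref{l:phi}(2), and we put $\Psi_\lambda=\Psi$. The two definitions agree where both apply. They give an equivariant homotopy on a neighborhood of the fixed set.

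We claim that no new fixed points appear if the neighborhood is small enough. This needs checking only near $K$. Suppose that $(q_i)=(\exp_cv_i)$ is fixed by $\Psi_\lambda$. Then $c$ is also the center of mass of the points $\varphi(q_i)=\exp_cv_i'$, and $v_i=\lambda v'_{i+1}$. The tuple is close to a point of $K$ at which the derivative of $\varphi$ is a scalar $a\in[0,1]$. Hence
$$|v_i'-v_k'-a(v_i-v_k)|\leq\epsilon|v_i-v_k|,$$
where $\epsilon$ can be made uniformly small by shrinking the neighborhood. Average over $k$ and use $\sum v_k=\sum v_k'=0$. This gives $|v'_i-av_i|\leq2\epsilon\max_k|v_k|$, and therefore
$$\max_i|v_i-\lambda av_{i+1}|\leq2\epsilon\max_k|v_k|.$$
The cyclic shift has no eigenvalue in $[0,\infty)$ on the tuples with sum zero. So the left side is at least a positive multiple of $\max_k|v_k|$, uniformly for $\lambda a\in[0,1]$. For small $\epsilon$ all the $v_i$ vanish, and then $\varphi(c)=c$. This proves the claim.

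Thus $\Psi$ and $\Psi_0$ have the same index. The image of $\Psi_0$ lies in the diagonal, on which $\Gamma$ acts trivially and $\Psi_0$ restricts to $\varphi$. Hence the index is the inflation of the index of $\varphi$.
\end{proof}

\subsection{The trace}

Write $N(1+x)=1+\xi$, with $\xi\in\pi_nF$. The action of the circle $\T/\Gamma$ on $F$ turns $\xi$ into a class in $\pi^0_\Gamma(S^1\times S^n)$. We write this class as $\xi+d\xi$, with $d\xi\in\pi_{n+1}F$. The same formula defines $d$ on $\pi_*^s(B\Gamma_+)$, and $d$ commutes with taking free components. Let $\eta\in\pi_1^s$ be the Hopf class.

\begin{lemma}\label{l:trace}
Let $Y$ be a fiberwise spectrum over $S^{n+1}$ with fiber $S^k$ and clutching class $x$. The trace of $s$ on $N(Y)=Y^{\wedge m}$ is
$$(-1)^k(1\pm d\xi+\eta\xi).$$
\end{lemma}

\begin{proof}
The object $L=N(Y)$ is invertible. So each endomorphism $h$ of $L$ is multiplication by a scalar $\deg h\in\pi^0_\Gamma(S^{n+1})$, and
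$$\tr h=\deg h\cdot\tr(\mathrm{id}_L).$$
Moreover $\tr(\mathrm{id}_L)$ is the scalar by which the interchange acts on $L\wedge L$.

For the constant family $Y=S^1$, the trace of $s$ is therefore the equivariant degree of $-s$ on $\R[\Gamma]$. This is $-1$, because $-s$ has no negative eigenvalue on the complement of the trivial summand. Traces are multiplicative, so we may suspend $Y$ and assume that $k$ is large and even. Then $L$ has fiber $S^W$, where $W=\R^k\otimes\R[\Gamma]$ is a complex representation. It is clutched by a family $T_o$, $o\in S^n$, of $\Gamma$--maps of $S^W$ representing $1+\xi$.

\emph{The scalar $\deg s$.} Extend the action on $W$ to $\T$, and let $r_\theta$, $0\leq\theta\leq1$, be the action of $e^{2\pi i\theta/m}$. This path of $\Gamma$--maps joins the identity to $s$. It deforms $s$ to the identity over each hemisphere of $S^{n+1}$. Over the equator the two deformations differ by the family of loops
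$$(\theta,o)\mapsto(r_\theta^{-1}T_o\,r_\theta)\,T_o^{-1}$$
in the units of $F$. Its class is $(1+\xi\pm d\xi)(1+\xi)^{-1}=1\pm d\xi$. Hence $\deg s=1\pm d\xi$.

\emph{The scalar $\tr(\mathrm{id}_L)$.} The invertible $\Gamma$--spectra form an infinite loop space $\mathrm{Pic}$, whose loop space is the space of units of $F$. The map $\mathrm{Pic}\to\Omega\mathrm{Pic}$ given by the interchange on $L\wedge L$ is multiplication by $\eta$. Indeed, by naturality it suffices to check this on the generator of $QS^0$, where the interchange of two points represents $\eta$; compare \cite{BW,Sc}. On the constant family $S^W$ the scalar is $1$, because $W$ is complex. Hence $\tr(\mathrm{id}_L)$ is represented by the composite of $T$ with the Hopf map $S^{n+1}\to S^n$. As $n\geq3$, this composite is $1+\eta\xi$.

Products of reduced classes on $S^{n+1}$ vanish, and the formula follows.
\end{proof}

\begin{lemma}\label{l:adams}
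If $w\in\pi_n^s(B\Gamma_+)$ satisfies $dw+\eta w=0$, then $\varepsilon(w)\in\pi_n^s$ has mod $p$ Adams filtration at least $j$.
\end{lemma}

\begin{proof}
Let $\ell$ be the Hopf line bundle over $X=\mathbb{CP}^\infty$. Then $B\Gamma=E\T/\Gamma$ is the circle bundle of $\ell^{m}$. Let $\mathrm{pr}:B\Gamma\to X$ be its projection. Dualize the fiberwise cofibration $S(\ell^m)_+\to S^0\to S^{\ell^m}$, using the invariant framing of the circles. This gives a cofibration of spectra
$$X^{-\ell^m}\longrightarrow X_+\stackrel{\mathrm{trf}}{\longrightarrow}\Sigma^{-1}B\Gamma_+.$$
The pullback of the circle bundle along $\mathrm{pr}$ is trivial, and its total space maps to $B\Gamma$ by the action of $\T/\Gamma$. The circle with its invariant framing represents $\eta$. Therefore $\mathrm{trf}\circ\mathrm{pr}=d+\eta$. By hypothesis, $\mathrm{pr}_*w$ lifts to $X^{-\ell^m}$.

The $p$--th power maps $S^{\ell^a}\to S^{\ell^{pa}}$ preserve the zero sections and have degree $p$ on the fibers. Their duals factor $X^{-\ell^m}\to X_+$ as
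$$X^{-\ell^{p^j}}\to X^{-\ell^{p^{j-1}}}\to\cdots\to X^{-\ell}\to X_+.$$
By the Thom isomorphism, each of the first $j$ maps is zero in mod $p$ homology. Since $\varepsilon(w)$ is the augmentation of $\mathrm{pr}_*w$, it factors through all of them.
\end{proof}

\begin{proposition}\label{p:vanish}
For all sufficiently large $j$, the $p$--primary component of $\nu_m(1+x)$ is zero.
\end{proposition}

\begin{proof}
The section of $E$ gives a splitting $\Sigma^\infty E_+\simeq\Sp\vee Y$, where $Y$ has fiber $S^n$ and clutching class $x$. Hence $\Sigma^\infty E^m_+$ is the wedge of $\Sp$, of $N(Y)$, and of spectra induced from proper subgroups $H$ of $\Gamma$. The trace of $s$ on an induced summand is zero. Indeed, coevaluation and evaluation are supported on the diagonal of $\Gamma/H\times\Gamma/H$, and $s$ has no fixed point on $\Gamma/H$.

By Proposition \ref{p:inflated} and Lemma \ref{l:trace}, the class $\pm d\xi+\eta\xi$ is inflated. Take free components and use $2\eta=0$. We find that $w=\xi^{\mathrm{fr}}$ satisfies $dw+\eta w=0$. By Lemma \ref{l:adams}, $\nu_m(1+x)=\varepsilon(w)$ has Adams filtration at least $j$. The Adams filtration of the $p$--primary part of the finite group $\pi_n^s$ has finite length, and the result follows.
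\end{proof}

\section{The Sphere Theorem}

\begin{proof}[Proof of Theorem \ref{t:ns}]
By Section 3, $M$ is the union of two discs, hence a homotopy sphere. For $n\leq6$ every such union is diffeomorphic to $S^n$, and every homotopy $7$--sphere bounds a parallelizable manifold \cite{C,KM}. Assume $n\geq8$ and $\alpha(M)=0$.

For any framing, $\alpha(x_M)=\alpha(M)=0$. Fix a prime $p$. By (C3) and Lemmas \ref{l:clutch} and \ref{l:section}, there is a framing for which $E$ has a section and the $p$--primary component of the clutching class is $\iota_*c$ for some $c\in\pi_nC$. By Proposition \ref{p:vanish}, $\nu_m(1+\iota_*c)=0$ when $j$ is large. By Theorem \ref{t:detect}, $c=0$.

The coset of $x_M$ modulo $\im J$ does not depend on the framing, and we have shown that its $p$--primary component vanishes for every $p$. Thus $x_M\in\im J$. By \cite[\S4]{KM}, $M$ bounds a parallelizable manifold. If $n$ is even, then $bP_{n+1}=0$ by \cite[Theorem 5.1]{KM}, and the $h$--cobordism theorem shows that $M$ is diffeomorphic to $S^n$.
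\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:radius}, $M$ carries a north--south family. Since $M$ has positive scalar curvature, $\alpha(M)=0$ by Hitchin's theorem \cite{H}. Apply Theorem \ref{t:ns}.
\end{proof}

\section{Applications}

\subsection{Volume and pinching}

\begin{corollary}
Let $M$ be a complete Riemannian $n$--manifold with $\sec\geq1$, whose volume is greater than half that of the unit $n$--sphere. Then $M$ is a homotopy sphere which bounds a parallelizable manifold. If $n$ is even, it is diffeomorphic to $S^n$.
\end{corollary}

\begin{proof}
By Bishop's inequality, a ball of radius $\pi/2$ has at most half the volume of the unit sphere. Hence $\rad M>\pi/2$.
\end{proof}

Real projective space shows that one half cannot be lowered.

\begin{corollary}
Let $M$ be complete, simply connected and of even dimension, with $\sec\geq1$ and conjugate radius greater than $\pi/2$. Then $M$ is diffeomorphic to $S^n$.
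\end{corollary}

\begin{proof}
By Klingenberg's theorem for even dimensions \cite[Chapter 5]{CE}, the injectivity radius equals the conjugate radius. Hence $\rad M>\pi/2$.
\end{proof}

The hypothesis holds when $1\leq\sec<4$. Thus the corollary contains the even--dimensional case of the theorem of Brendle and Schoen for global strict quarter--pinching.

\subsection{Model surfaces}

Let $\widetilde M$ be a compact model surface of revolution, and let $R^*$ be as in \cite[Lemma 7.1]{HI}. We use the terminology of that paper.

\begin{corollary}
Suppose that for every $o\in M$ the following hold: $\widetilde M$ has weaker radial attraction than $(M,o)$, no minimizing geodesic has a bad encounter with the cut locus, and $o$ is critical for the distance from some point at distance greater than $R^*$. Then $M$ carries a north--south family. In particular, if $n$ is even and $\alpha(M)=0$, then $M$ is diffeomorphic to $S^n$.
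\end{corollary}

\begin{proof}
The proof of \cite[Proposition 7.2]{HI} shows that $M$ is compact and that the only critical point of $L_o$ other than $o$ is its maximum point $A(o)$. It also shows that, when $R^*\leq d(o,q)<d(o,A(o))$, every geodesic triangle with vertices $o$, $A(o)$ and $q$ has an obtuse angle at $q$. If the radius of the model is attained, both statements follow from the Maximal Radius Theorem of \cite{HI}. Hence Proposition \ref{p:crit} applies with $\delta=\rad M-R^*>0$.
\end{proof}

\end{document}
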